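# Weak coupling limit of the q-Whittaker growth model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin, Corwin and Toninelli obtained the additive stochastic heat equation from the (2+1)-dimensional q-Whittaker growth model by sending q → 1 first and the observation scale M → ∞ afterwards. We take the two limits together for the stationary particle system, allowing M to be exponentially large in 1/(1−q). If (1−q) log M → λ with λ small enough, the height process converges to a stochastic heat equation whose diffusivity and noise variance are multiplied by √(1+𝔠λ), with 𝔠 > 0 explicit. In this range the nonlinearity is therefore irrelevant exactly when λ = 0.

## 1. Introduction

### The model

Let $q=e^{-\epsilon}$. As in [BCT], there are $m$ rows, each with $m$ particles on a ring of $L$ sites, in the winding sector $m_2$. The lifted positions $x:\mathbb Z^2\to\mathbb Z$ satisfy $x_{p+(m,0)}=x_p+L$ and $x_{p+(-m_2,m)}=x_p$. The gaps
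$$E^1_p=x_p-x_{p+(-1,1)}-1\ge0,\qquad E^2_p=x_{p+(0,1)}-x_p\ge 0$$
are functions on $\Lambda=\mathbb Z^2/\langle(m,0),(-m_2,m)\rangle$. Put $p'=p-(0,1)$, $p''=p+(1,-1)$ and
$$r_p=\frac{(1-q^{E^1_{p''}})(1-q^{E^1_{p'}+E^2_{p'}+1})}{1-q^{E^2_{p'}+1}}.$$
Particle $p$ jumps by $+1$ at rate $\epsilon^{-1}r_p$, pushing the column of particles directly above it. Let $\mathcal L$ be the generator of the gap process. By [CT, Theorem 1], whose balance equations involve only the gaps, the measure
$$\pi\propto\prod_p\binom{E^1_p+E^2_p}{E^1_p}_q$$
is stationary. The fluctuation field is the periodic function $\eta_p=\sqrt\epsilon\,(x_p-X_p)$, where $X_p=\frac Lm(p_1+\frac{m_2}mp_2)$.

The spatial average $\bar u$ of $\epsilon(E^1_p,E^2_p)$ is deterministic. We assume $\bar u\to b=(b_1,b_2)\in(0,\infty)^2$; these are the parameters $B,C$ of [BCT]. Set $\alpha=e^{-b_1}$, $\beta=e^{-b_2}$ and
$$\mathsf f_1=\frac{\alpha}{1-\alpha},\quad \mathsf f_2=\frac\beta{1-\beta},\quad \mathsf f_3=\frac{\alpha\beta}{1-\alpha\beta},\quad v=\frac{(1-\alpha)(1-\alpha\beta)}{1-\beta},$$
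$$\omega^0(k)=\mathsf f_1(k_1-k_2)^2+\mathsf f_2k_2^2-\mathsf f_3k_1^2,\qquad U_0=v\,(\mathsf f_1+\mathsf f_3,\,-\mathsf f_1-\mathsf f_2).$$
The form $\omega^0$ is positive definite. Let $-\Delta_b$ be the operator with symbol $\omega^0$.

### Previous results

Borodin, Corwin and Toninelli [BCT] showed that $\eta$, suitably centred, converges to a system of linear SDEs as $\epsilon\to0$ with $m$ fixed. They then showed that the large-scale covariances of these SDEs along characteristics are those of the additive stochastic heat equation. Chen [Ch1] upgraded the second step to convergence in path space. Analogous results for triangular arrays are in [BCF, Ch2]. In all these works the first limit removes the nonlinearity before large scales are considered.

For the continuum anisotropic KPZ (AKPZ) equation with a Fourier cutoff, Cannizzaro, Erhard and Toninelli proved logarithmic superdiffusivity [CET1] and a weak coupling limit with renormalised coefficients [CET2]. Moulard [Mo] recently proved a superdiffusive invariance principle for two-dimensional ASEP, which belongs to the Burgers class. These works use the orthogonal chaos decomposition of a Gaussian or product invariant measure, and $\pi$ is neither. The diffusivity of microscopic AKPZ growth models is listed as an open problem in [CaT].

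### The result

Test functions $\varphi$ are real, with $\hat\varphi\in C_c^\infty(\mathbb R^2\setminus\{0\})$, where $\hat\varphi(k)=\int\varphi(y) e^{-ik\cdot y}dy$. For $U\in\mathbb R^2$ define
$$\mathcal Y_t(\varphi)=M^{-2}\sum_{p\in\mathbb Z^2}\varphi\Big(\frac{p+M^2tU}{M}\Big)\,\eta_p(M^2t).$$
For large $M$ this is unchanged when a constant is added to $\eta$.

**Theorem.** *For every $b\in(0,\infty)^2$ there is $\lambda_0>0$ with the following property. Suppose that*
$$\epsilon\to0,\quad \bar u\to b,\quad M\to\infty,\quad m/M\to\varrho\in[1,\infty],\quad \epsilon\log m\le\lambda_0,\quad \epsilon\log M\to\lambda,$$
*and start the process from $\pi$. There are deterministic velocities $U\to U_0$, independent of $M$, such that for any test functions $\varphi_1,\dots,\varphi_n$ the process $(\mathcal Y_t(\varphi_i))_{i\le n}$ converges in law in $D([0,\infty);\mathbb R^n)$. The limit is the stationary solution of*
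$$\partial_t\mathcal Y=\frac{v\nu}2\Delta_b\mathcal Y+\sqrt{v\nu}\,\dot{\mathsf W},$$
*where $\dot{\mathsf W}$ is space-time white noise and*
$$\nu=\nu(\lambda)=\sqrt{1+\mathfrak c\lambda},\qquad \mathfrak c=\frac{(1+\beta)^2-4\alpha\beta^2}{2\pi(1-\beta)^2\sqrt{\alpha\beta(1-\alpha\beta)}}>0 .$$
*That is, the limit is centred Gaussian with covariance*
$$\mathbb E\,\mathcal Y_t(\varphi_1)\mathcal Y_s(\varphi_2)=\int\frac{\hat\varphi_1(k)\overline{\hat\varphi_2(k)}}{\omega^0(k)}\,e^{-v\nu\omega^0(k)|t-s|/2}\,\mathfrak m(dk).\tag{1}$$
*Here $\mathfrak m=(2\pi)^{-2}dk$ if $\varrho=\infty$. Otherwise $\mathfrak m$ is $\varrho^{-2}$ times counting measure on $\frac{2\pi}\varrho\{(j_1,\,j_2+\frac{b_2}{b_1+b_2}j_1):j\in\mathbb Z^2\}$.*

For $\lambda=0$ this gives the equation of [BCT] as a joint, functional limit of the particle system itself. For $\lambda>0$ the limit is different. To my knowledge this is the first weak coupling limit for a microscopic AKPZ growth model.

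The theorem concerns stationary initial data, whereas [BCT] start near the crystal $X$. It does not cover large $\lambda$ or fixed $q$.

### Method

Section 3 replaces $\pi$ by a uniformly log-concave continuous measure $\mu$. Sections 4 and 5 show that on the Appell polynomials of $\mu$ the generator acts, up to small errors, like the AKPZ generator on Wiener chaos. This is the main new step. It uses a Helffer–Sjöstrand type covariance formula, the small-contrast $\ell^p$ argument of Naddaf and Spencer [NS], and an expansion of an averaged symbol in the spirit of [CN, B]. Section 6 adapts, with proofs, the replacement lemma and ansatz of [CET2, CGT].

## 2. A continuous model

Constants may depend on $b$ and on the degrees of the polynomials involved, but not on $\epsilon,m,M$. A quantity is *negligible*, written $\mathrm{negl}$, if it is $O(\epsilon^{-C}m^{C_0}e^{-c_0/\epsilon})$ with $C_0,c_0>0$ **independent of the degrees**. Only finitely many pairs $(C_0,c_0)$ occur. We choose $\lambda_0$ so small that every negligible quantity is $o(m^{-4})$.

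### The potential

We have $\binom{E^1+E^2}{E^1}_q=e^{-S_\epsilon(\epsilon E)/\epsilon}$, where
$$S_\epsilon(u)=-\sum_{n\ge1}\frac{\epsilon}{n(e^{n\epsilon}-1)}(1-e^{-nu_1})(1-e^{-nu_2}).$$
For real $E$ this is the usual extension by $q$-Gamma functions. As $\epsilon\to0$, $S_\epsilon$ converges to a limit $S_0$, uniformly on $[0,\infty)^2$ and on a complex neighbourhood of $b$. Moreover
$$\Sigma:=S_0''(b)=\begin{pmatrix}\mathsf f_1-\mathsf f_3&-\mathsf f_3\\-\mathsf f_3&\mathsf f_2-\mathsf f_3\end{pmatrix},\qquad \det\Sigma=\mathsf f_3 .$$
Since $b$ is arbitrary, $S_0$ is strictly convex in the open quadrant.

The Hessian $Q$ of $b\mapsto v=1-\alpha+(1-\alpha)^2\mathsf f_2$ has entries
$$Q_{11}=-\alpha+2\alpha(2\alpha-1)\mathsf f_2,\qquad Q_{12}=-2\alpha(1-\alpha)\mathsf f_2(1+\mathsf f_2),$$
$$Q_{22}=(1-\alpha)^2\mathsf f_2(1+\mathsf f_2)(1+2\mathsf f_2).$$
Substitution shows that $\hat Q=\Sigma^{-1/2}Q\Sigma^{-1/2}$ has trace zero and that its eigenvalues $\pm w$ satisfy
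$$\mathfrak c=\frac{w^2}{2\pi v^2\sqrt{\det\Sigma}}.\tag2$$
The values $v=1$, $\Sigma=1$, $w=2$ would give the constant $2/\pi$ of [CET2].

Let $\Sigma_\epsilon=S_\epsilon''(\bar u)$ and
$$\xi_p=(D\eta)_p=\Sigma_\epsilon^{1/2}\big(\eta_p-\eta_{p+(-1,1)},\ \eta_{p+(0,1)}-\eta_p\big).$$
We attach $\xi_p$ to the triangle $\{p,\,p+(-1,1),\,p+(0,1)\}$. Let $V_\epsilon(z)$ be $S_\epsilon(\bar u+\Sigma_\epsilon^{-1/2}z)$ minus its affine part at $0$. Since $\sum_p\xi_p=0$, we have $\pi\propto\exp(-\epsilon^{-1}\sum_p V_\epsilon(\sqrt\epsilon\xi_p))$.

### Fourier notation

Let $\mathcal G\subset(\mathbb R^2)^\Lambda$ be the range of $D$, let $P$ be the orthogonal projection on $\mathcal G$, and let $\omega=DD^*$. We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, and $|\cdot|_s$ for $\ell^s(\Lambda)$ norms. The pairing $\langle\cdot,\cdot\rangle$ is extended bilinearly to complex vectors.

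For $k\in(-\pi,\pi]^2$ in the dual group of $\Lambda$, put $\mathsf s_k(p)=m^{-1}e^{ik\cdot p}$. Then $D\mathsf s_k=d(k)\mathsf s_k$ with $d(k)\in\mathbb C^2$, and $\omega_k:=|d(k)|^2\asymp|k|^2$. The vectors $e_k=\omega_k^{-1/2}D\mathsf s_k$, $k\ne0$, form an orthonormal eigenbasis of $\omega$. As $k,\epsilon\to0$ we have $\omega_k/\omega^0(k)\to1$. Also
$$\epsilon m^{-2}\sum_{k\neq0}\omega_k^{-1}\le C\epsilon\log m\le C.\tag3$$

The symbol $\hat P(k)=d(k)\overline{d(k)}^{\,T}/\omega_k$, with $\hat P(0)=0$, satisfies Mikhlin's bounds. Cut it off smoothly on $|k|\le c/m$, apply the multiplier theorem on $\mathbb Z^2$, and periodise. This gives
$$\|P\|_{\ell^s\to\ell^s}\le C_P\qquad(6/5\le s\le6),\tag4$$
uniformly in $\Lambda$. By the Marcinkiewicz–Zygmund theorem, (4) also holds for Hilbert-valued functions.

### Cutoffs

Fix a smooth $\vartheta$ that equals $1$ on the unit disc and is supported in the disc of radius $2$. For a small fixed $\kappa>0$ put
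$$\tilde V(z)=\tfrac12|z|^2+\vartheta(z/\kappa)\big(V_\epsilon(z)-\tfrac12|z|^2\big),\qquad W(z)=\epsilon^{-1}\tilde V(\sqrt\epsilon z).$$
Let $\mu\propto e^{-\sum_p W(\xi_p)}d\xi$ on $\mathcal G$. Let $\mathsf a$ be multiplication by $W''(\xi_p)-1$. Then
$$|\mathsf a_p|\le \min(C\kappa,\,C\sqrt\epsilon|\xi_p|),\qquad |W^{(j)}|\le C_j\epsilon^{(j-2)/2}\quad(j\ge3).$$
Choose $\kappa$ so that $C_P\sup|\mathsf a_p|\le1/8$.

The rate $r_p$ is an analytic function of $(z,z')=\sqrt\epsilon(\xi_{p'},\xi_{p''})$ near $0$. Define $\tilde r_p$ by keeping its affine part and multiplying the remainder by $\vartheta(z/\kappa)\vartheta(z'/\kappa)$. Write
$$\tilde r_p=\bar r+\sqrt\epsilon\rho_p,\qquad \rho_p=(A\eta)_p+\chi_p(\xi),\qquad \chi_p(0)=0,\quad\chi_p'(0)=0 .$$
Then $|\chi_p^{(j)}|\le C_j\epsilon^{(j-1)/2}$ for $j\geq1$. The operator $A$ has symbol
$$a_1(e^{i(k_1-k_2)}-1)+a_2(e^{-ik_2}-1)-a_3(e^{-ik_1}-1),\qquad a_i\to v\mathsf f_i.$$
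Hence there is $U_1\to U_0$ such that
$$A(k)=iU_1\cdot k-(\tfrac v2+o(1))\,\omega_k\qquad(k,\epsilon\to0).\tag5$$
Scalar Fourier multipliers also act on $\mathcal G$, diagonally in the basis $(e_k)$.

We write $\|\cdot\|_s$ for $L^s(\mu)$ norms, $\nabla$ for the gradient on $\mathcal G$, and $\nabla^*$ for its adjoint in $L^2(\mu)$. Put
$$\mathcal E(g,g')=\mu\langle\nabla g,\omega\nabla g'\rangle=\sum_p\mu(\partial_{\eta_p}g\,\partial_{\eta_p}g'),\qquad\mathcal E(g)=\mathcal E(g,g),\qquad \mathcal D(g)=-\pi(g\mathcal Lg).$$
Since $W''\ge1/2$, the Bakry–Émery criterion gives Gaussian concentration and, for Hilbert-valued $Y$,
$$\|Y-\mu Y\|_s\le C_s\|\nabla Y\|_s\qquad(2\le s<\infty).\tag6$$
Translation invariance gives $\mu\xi=0$, so $\xi_p$ has uniformly Gaussian tails.

A triangle is *$\delta$-bad* if $\sqrt\epsilon|\xi_p|>\delta$, and *$\delta$-good* otherwise. Let $N_\delta$ be the number of $\delta$-bad triangles. Define
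$$\tilde{\mathcal L}\Phi=\epsilon^{-1}\sum_p\tilde r_p\,\big[\Phi(\eta+\sqrt\epsilon1_p)-\Phi(\eta)\big].$$

**Lemma 1.** *For every polynomial $\Phi$ on $\mathcal G$, $|\mu(\tilde{\mathcal L}\Phi)|\le\mathrm{negl}\cdot\|\Phi\|_2$.*

*Proof.* A change of variables gives $\mu(\tilde{\mathcal L}\Phi)=\epsilon^{-1}\mu\big(\Phi\sum_p(r^*_p-\tilde r_p)\big)$, where $r_p^*(\eta)=(\tilde r_p\mu)(\eta-\sqrt\epsilon1_p)/\mu(\eta)$ has bounded moments. On $\{N_{\kappa/2}=0\}$ the functional equation of the $q$-Gamma function gives
$$r^*_{p'}=\frac{(1-q^{E^1_{p'}})(1-q^{E^1_{p''}+E^2_{p'}+1})}{1-q^{E^2_{p'}+1}},\qquad\text{so}\qquad r_p-r^*_{p'}=q^{E^1_{p'}}-q^{E^1_{p''}}.$$
The sum over $p$ therefore vanishes on this event, whose complement has negligible probability. Apply Hölder's inequality. ∎

## 3. Removing the lattice

We need a convex minorant of the true potential. By strict convexity of $S_0$ and the convergence above, there is a small $\tau>0$ with $V_\epsilon(z)\ge\tau|z|$ for $|z|\ge\kappa$ in the domain of $V_\epsilon$. Put
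$$V^-(z)=\inf_y\{\tilde V(z-y)+\tau|y|\}.$$
Then $V^-\le\min(\tilde V,\tau|\cdot|)\le V_\epsilon$. Both $V=\tilde V$ and $V=V^-$ satisfy $0\le V''\le2$. Both equal $V_\epsilon$ on a fixed disc $|z|\le\kappa'$, on which $V''\ge1/2$. Set $\mathcal O=\{N_{\kappa'/2}=0\}$.

Colour $\Lambda$ with seven colours so that the vertices of each triangle have different colours. For $0\le i\le7$ define a probability measure $\mu_i\propto\exp(-\epsilon^{-1}\sum_p V(\sqrt\epsilon\xi_p))$ as follows. The variable $\eta_p$ ranges over $\sqrt\epsilon(\mathbb Z-X_p)$ if $p$ has colour at most $i$, and over $\mathbb R$ otherwise. Configurations are taken modulo a global shift by $\sqrt\epsilon\mathbb Z$. Let $\mathsf E_i$ be conditional expectation under $\mu_i$ given all colours other than $i$; the conditional law is a product measure. Unless stated otherwise $V=\tilde V$, so that $\xi$ has law $\mu$ under $\mu_0$.

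A polynomial $\Phi$ of bounded degree is *moderate* if $\|\nabla^j\Phi\|_s\le C_s$ for all $j\ge0$ and $s<\infty$. A function is *tame* if it is a sum of $O(m^6)$ products of boundedly many factors of the following kinds:

- constants of size $O(\epsilon^{-C})$;
- moderate polynomials;
- rates $\tilde r_p$, possibly evaluated after one jump.

By Taylor's formula, a tame $F$ has a polynomial majorant $R\ge|F|$ of bounded degree, with $\|R\|_s\le C_s\epsilon^{-C}m^6$ and the following property. If the three triangles at $p$ are $\kappa'/2$-good, then $t\mapsto F(\eta+t1_p)$ is holomorphic and bounded by $R(\eta)$ on $|t|\le\kappa''\epsilon^{-1/2}$. The constant $\kappa''>0$ does not depend on $F$.

**Lemma 2.**

*(a) For fixed $\delta>0$, the probabilities $\mu_i(N_\delta>0)$ and $\pi(N_\delta>0)$ are negligible. Here $c_0$ and $\lambda_0$ may depend on $\delta$.*

*(b) If $F$ is tame, and $|g|\le1$ does not depend on the variables of colour $i$, then $\mu_i(gF)=\mu_{i-1}(gF)+\mathrm{negl}$.*

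*(c) If $F$ is tame and $|g|\le1$, then $\pi(g1_{\mathcal O}F)=\mu_7(gF)+\mathrm{negl}$. In particular $\pi(1_{\mathcal O}F)=\mu(F)+\mathrm{negl}$.*

*Proof.* Steps 1–3 apply to both choices of $V$, with $F=R=1$ when $V=V^-$. We may assume $\delta\le\kappa'$.

*Step 1: bad triangles under $\mu_0$.* Integration by parts gives
$$\mu_0\sum_p\epsilon^{-1/2}\xi_p\cdot V'(\sqrt\epsilon\xi_p)=m^2-1.$$
By convexity and translation invariance, a given triangle is thus $\delta/2$-bad with probability $O(\epsilon)$.

Fix a set $S$ of triangles. With probability at least $1/2$, at least half of them are $\delta/2$-good. Take one such configuration and one in which all of $S$ is $\delta$-bad. The energy of their midpoint is below the average of their energies by at least $c\delta^2|S|/\epsilon$. The Prékopa–Leindler inequality gives
$$\mu_0(\text{all of $S$ is $\delta$-bad})\le2e^{-c\delta^2|S|/\epsilon}.$$
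Expanding $B^{N_\delta}$ as a sum over $S$, we obtain the case $i=0$ of
$$\mu_i(B^{N_\delta})=1+\mathrm{negl}\qquad\text{for every fixed }B\ge1,\tag7$$
with $c_0$ independent of $B$.

*Step 2: one site.* Let $\psi(y)$ be the energy as a function of $y=\eta_p$, so that $0\le\psi''\le C$. Call $p$ *calm* if, for some value of $\eta_p$, its three triangles are $\delta_1$-good. Here $\delta_1\ll\kappa''$ is fixed. We claim that, for tame $F$ and also for $F=R$,
$$\Big|\sqrt\epsilon\sum_yFe^{-\psi}-\int Fe^{-\psi}\Big|\le\varsigma_p\int Re^{-\psi},\qquad\varsigma_p=C\epsilon^{-C}e^{-c_0/\epsilon}+C1_{\{p\text{ not calm}\}}.\tag8$$

Each lattice point $y$ has an adjacent interval of length $\sqrt\epsilon$ on which $\psi\le\psi(y)+C\epsilon$. Since $R\ge0$ has bounded degree, $R(y)$ is at most a constant times the mean of $R$ on that interval. This proves (8) with a constant in place of $\varsigma_p$.

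Suppose now that $p$ is calm, and let $y_*$ minimise $\psi$. For $|s+it|\le\kappa''\epsilon^{-1/2}$,
$$\operatorname{Re}\psi(y_*+s+it)\ge\psi(y_*)+cs^2-Ct^2.$$
Take a rectangle about $y_*$ with half-width about $\frac12\kappa''\epsilon^{-1/2}$ and half-height $c_1\epsilon^{-1/2}$, whose vertical sides pass midway between lattice points. By the residue theorem, the difference between the sum and the integral inside it is a sum of two contour integrals, over the upper and lower halves of its boundary. The integrands are $Fe^{-\psi}/(e^{\mp2\pi i(y-y_0)/\sqrt\epsilon}-1)$, where $y_0$ is a lattice point.

Apart from the factor $Fe^{-\psi(y_*)}$, they are $O(e^{-(2\pi c_1-Cc_1^2)/\epsilon})$ on the horizontal sides and $O(e^{-(c\kappa''^2-Cc_1^2)/\epsilon})$ on the vertical sides. Both are exponentially small if $c_1$ is small. The real tails outside the rectangle are exponentially small by convexity. Finally, $|R(y)|\le C(1+|y-y_*|)^C\int_{y_*}^{y_*+1}R$ for complex $y$. This proves (8).

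*Step 3: one colour.* Apply (8) successively at all sites of colour $i$. Put $\Xi=\prod_p(1+\varsigma_p)$, so that $\Xi\le(1+\mathrm{negl})B^{N_{\delta_1}}$ for some fixed $B$. Let $\mathcal Z_i$ be the partition function of $\mu_i$, with lattice sums weighted by $\sqrt\epsilon$. For any $g$ not depending on colour $i$,
$$\Big|\frac{\mathcal Z_i}{\mathcal Z_{i-1}}\mu_i(gF)-\mu_{i-1}(gF)\Big|\le\mu_{i-1}\big(|g|(\Xi-1)R\big).\tag9$$

Assume (7) for $i-1$. Then $\mu_{i-1}((\Xi-1)^2)$ is negligible, and hence $\mathcal Z_i/\mathcal Z_{i-1}=1+\mathrm{negl}$. If the triangles at a site are $\delta/C$-good, resampling that site makes one of them $\delta$-bad with probability at most $e^{-c/\epsilon}$. Therefore
$$\mathsf E_iB^{N_\delta}\le(1+\mathrm{negl})B^{3N_{\delta/C}},$$
where the right side may be evaluated at any real values of the colour-$i$ variables. Now (9) with $F=R=1$ and $g=\mathsf E_iB^{N_\delta}$, together with Cauchy–Schwarz, gives (7) for $i$.

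The same inequality applied to powers of $R$ gives $\mu_i(R^s)\le C\mu_{i-1}(R^{2s})^{1/2}$ for integers $s$. So the moment bounds on $R$ hold under every $\mu_i$, and (9) gives (b).

*Step 4: the true measure.* The unnormalised weights of $\pi$ are at most those of $\mu_7$ for $V=V^-$, with equality on $\{N_{\kappa'}=0\}$. Together with (7), this proves (a). On that event the weights also agree with those for $V=\tilde V$, so $\pi=(1+\mathrm{negl})\mu_7$ there. Cauchy–Schwarz gives (c). ∎

Part (a) is the concentration of $\pi$ on the crystal that was conjectured in the introduction of [BCT].

**Lemma 3 (transfer).** *For each function $g$ of the gaps with $|g|\le1$, there is a Lipschitz function $\tilde g$ on $\mathcal G$ with $|\tilde g|\le1$ and*
$$\mathcal E(\tilde g)\le C\mathcal D(g)+\mathrm{negl},$$
*such that for every tame $F$ with $O(m^2)$ terms*
$$|\pi(g1_{\mathcal O}F)-\mu(\tilde gF)|\le C\mathcal D(g)^{1/2}\mathcal E(F)^{1/2}+\mathrm{negl}.$$
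*The constant $C$ does not depend on degrees. Moreover, if $\Phi$ is moderate, then $\mathcal L(1_{\mathcal O}\Phi)-1_{\mathcal O}\tilde{\mathcal L}\Phi$ is negligible in $L^1(\pi)$, and $\mathcal D(1_{\mathcal O}\Phi)\le C\mathcal E(\Phi)+\mathrm{negl}$.*

*Proof.* Let $\partial_p^\epsilon$ be the forward difference quotient in $\eta_p$ with step $\sqrt\epsilon$. For $V=\tilde V$ we have $c\le\psi''\le C$. Consider a discrete one-site law with weights $e^{-\psi}$ and edge resistances $\epsilon e^{\psi}$. The mass beyond a point $y$, as seen from the mode, is at most $C\epsilon^{-1/2}e^{-\psi(y)}$. The resistance between $y$ and the mode is at most $C\epsilon^{1/2}e^{\psi(y)}$. The discrete Hardy inequality [Mi] bounds the Poincaré constant by four times the supremum of the product of these two quantities. Hence $\operatorname{Var}g\le C\,\mathbb E|\partial_p^\epsilon g|^2$, and this inequality tensorises over a colour.

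Extend $g$ by zero to a function $g_7$ on the support of $\mu_7$, and set $g_{i-1}=\mathsf E_ig_i$. Let $\mathcal D_i=\mu_i\sum_p|\partial_pg_i|^2$, where $\partial_p$ means $\partial_p^\epsilon$ at discrete sites and the derivative at continuous sites. On $\mathcal O$ there is no pushing and $r_p\ge c$. So $\mathcal D_7\le C\mathcal D(g)+\mathrm{negl}$.

Let $p$ have colour different from $i$. Increasing $\eta_p$ by $t\le\sqrt\epsilon$ multiplies the conditional law of colour $i$ by a density $\mathsf w$. This density depends only on the neighbours of $p$, and $\log\mathsf w$ is $Ct$-Lipschitz. The one-site laws have Gaussian tails, so $\mathsf E_i(\mathsf w-1)^2\le Ct^2$. The increment of $g_{i-1}$ equals
$$\mathsf E_i\big[\mathsf w\,(g_i(\cdot+t1_p)-g_i)\big]+\mathsf E_i[(\mathsf w-1)g_i].$$
Cauchy–Schwarz and the one-site Poincaré inequality give
$$|\partial_pg_{i-1}|^2\le C\,\mathsf E_i\sum_{\tilde p}|\partial_{\tilde p}g_i|^2,$$
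where $\tilde p$ runs over $p$ and its neighbours. By induction, all these derivatives are bounded by $C\epsilon^{-1/2}$. Lemma 2(b) with $F=1$ then gives $\mathcal D_{i-1}\le C\mathcal D_i+\mathrm{negl}$. Let $\tilde g$ be the average of $g_0$ over global shifts. Then $\mathcal E(\tilde g)\le\mathcal D_0$, which proves the first bound.

Next, $\mu_i(g_iF)-\mu_i(g_{i-1}F)$ is an averaged conditional covariance. It is therefore at most
$$C\mathcal D_i^{1/2}\Big(\mu_i\sum_p|\partial^\epsilon_pF|^2\Big)^{1/2}$$
in absolute value. The function $\sum_p|\partial^\epsilon_pF|^2$ is tame, so here $\mu_i$ may be replaced by $\mu$. On $\mathcal O$, shifting one coordinate by at most $\sqrt\epsilon$ changes the density of $\mu$ by a bounded factor. Hence
$$\mu\sum_p|\partial_p^\epsilon F|^2\le C\mathcal E(F)+\mathrm{negl}.\tag{10}$$
Also $\mu_i(g_{i-1}F)=\mu_{i-1}(g_{i-1}F)+\mathrm{negl}$ by Lemma 2(b). Summing over $i$ proves the second bound.

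Finally, a jump changes each gap by at most one. So $\mathcal L(1_{\mathcal O}\Phi)=1_{\mathcal O}\tilde{\mathcal L}\Phi$ outside $\{N_{\kappa'}=0,\ N_{\kappa'/4}>0\}$, and every jump into or out of $\mathcal O$ starts in this event. Lemma 2 and (10) give the last two claims. ∎

## 4. Calculus for the continuous measure

### Appell polynomials

Let $Z_h=e^{\langle h,\xi\rangle}/\mu(e^{\langle h,\xi\rangle})$ and $\mu_h=Z_h\mu$, for $h\in\mathcal G$. For $c\in\mathcal G^{\otimes n}$ set
$$I(c)=\langle\partial_h^nZ_h|_{h=0},c\rangle.$$
This depends only on the symmetrisation of $c$, and we extend it linearly to sums of tensors of different degrees. Let $I^i(c)$ be the $\mathcal G$-valued polynomial obtained by leaving slot $i$ free and applying $I$ to the other slots. Define $I^{ij}(c)$ in the same way. For $n\ge1$,
$$\mu I(c)=0,\qquad\nabla I(c)=\sum_iI^i(c).$$
Let $\omega_{(i)}$ be $\omega$ acting on slot $i$, and put $\Omega=\sum_i\omega_{(i)}$. For symmetric $f$ of degree $n$ write $|f|_\pm^2=n!\,|\Omega^{\pm1/2}f|^2$. For sums of different degrees we add the squares.

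**Lemma 4.** *Let $c\in\mathcal G^{\otimes n}$ with $n\ge1$.*

*(a) $\|I(c)\|_s\le C_s|c|$ and $\|\nabla^*I^i(c)-I(c)\|_2\le C\sqrt\epsilon|c|$. Both bounds also hold with additional free slots.*

*(b) For symmetric $f$, $\|I(f)\|_2^2=(1+O(\sqrt\epsilon))\,n!|f|^2$ and $\mathcal E(I(f))=(1+O(\sqrt\epsilon))|f|_+^2$.*

*(c) For Lipschitz $g$ with $|g|\le1$,*
$$\mathcal E(g,I(\Omega^{-1}c))=\mu(gI(c))+O(\sqrt\epsilon|c|),$$
$$\mathcal E(g,I(\Omega^{-1}c))=\mu\langle\nabla g,I^1(c)\rangle+O\big(\sqrt\epsilon\,\mathcal E(g)^{1/2}|\omega_{(1)}^{-1/2}c|\big).$$

*Proof.* (a) The first bound follows by iterating (6). For the second, the commutation relation $\nabla\nabla^*X=\nabla^*\nabla X+X+P\mathsf aX$ gives
$$\nabla\big(\nabla^*I^i(c)-I(c)\big)=P\mathsf aI^i(c)+\sum_{j\ne i}\big(\nabla^*I^{ij}(c)-I^j(c)\big),$$
where $\nabla^*$ acts on slot $i$. Using $|\mathsf a_p|\le C\sqrt\epsilon|\xi_p|$ and Hölder's inequality site by site, the first term has norm at most $C\sqrt\epsilon|c|$. Conclude by (6) and induction on $n$.

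(b) By (a),
$$\|I(f)\|_2^2=\mu\langle I^1(f),\nabla I(f)\rangle+O(\sqrt\epsilon|f|^2)=n\|I^1(f)\|_2^2+O(\sqrt\epsilon|f|^2).$$
Induction gives the first claim. Applied to $\omega^{1/2}\nabla I(f)$, it gives the second.

(c) Put $c_i=\omega_{(i)}\Omega^{-1}c$, so that $\sum_ic_i=c$. The left side equals $\sum_i\mu\langle\nabla g,I^i(c_i)\rangle$, and (a) gives the first formula. For the second we may assume $g$ smooth. By (a), for $j\ne i$ and any tensor $c'$,
$$\mu\langle\nabla g,I^i(c')\rangle=\mu\langle\nabla^2g,I^{ij}(c')\rangle+O\big(\sqrt\epsilon\,\mathcal E(g)^{1/2}|\omega_{(i)}^{-1/2}c'|\big).$$
The main term is symmetric in $i,j$. Both $|\omega_{(i)}^{-1/2}c_i|$ and $|\omega_{(1)}^{-1/2}c_i|$ are at most $|\omega_{(1)}^{-1/2}c|$. We may therefore replace $I^i(c_i)$ by $I^1(c_i)$ and sum over $i$. ∎

For a smooth family $Y_h(\xi)$, put $Y_h^\circ=Y_h-\mu_hY_h$. For symmetric $f$ of degree $n$, let $\{Y\}_jf$ be the contraction of $\partial_h^j(Y_hZ_h)|_{h=0}$ with $j$ slots of $f$, and write $\{Y\}f=\{Y\}_nf$. Then $\{Y^\circ\}_jf$ has mean zero, and its gradient is $\{\nabla Y\}_jf+j\{Y^\circ\}_{j-1}f$. By (6) and induction,
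$$\|\{Y^\circ\}f\|_2+\|\nabla\{Y^\circ\}f\|_2\le C\sum_{j\le n}\|\{\nabla Y\}_jf\|_2.\tag{11}$$

### A covariance formula

The measure $\mu_h$ is reversible for the auxiliary diffusion
$$d\xi_t=(h-PW'(\xi_t))\,dt+\sqrt2\,d\mathsf W_t,$$
where $\mathsf W$ is a Brownian motion in $\mathcal G$. Let $\mathcal P^h_t$ be its semigroup. For $F$ with bounded derivatives put $\theta_hF=\int_0^\infty\nabla\mathcal P_t^hF\,dt$. Then
$$\operatorname{Cov}_{\mu_h}(F,g)=\mu_h\langle\theta_hF,\nabla g\rangle.\tag{12}$$
Let $J_{t,s}$ be the propagator of $\dot y=-y-P\mathsf a(\xi_t)y$, precomposed with $P$. By (4), $J_{t,s}$ and its transpose have norm at most $Ce^{-(t-s)/2}$ on all the spaces in (4), including the Hilbert-valued ones.

In the next lemma, $\zeta=(\zeta_p)_{p\in\Lambda}$ is $\rho$, $\chi$, or a component of $\xi$. In each case $\zeta_p$ is local and $|\zeta_p^{(j)}|\le C_j\epsilon^{(j-1)/2}$ for $j\ge1$. Define
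$$\Gamma_h[\phi,y,z]=\big\langle y,\nabla_z\theta_h\langle\phi,\zeta\rangle\big\rangle.$$
This is a function of $\xi$. Let $\mathcal H$ be any Hilbert space.

**Lemma 5.**

*(a) For $a\ge1$, the map $\partial_h^a\mu_h\zeta:\mathcal G^{\otimes a}\to\ell^2$ has operator norm at most $C\epsilon^{(a-1)/2}$.*

*(b) For $a\ge2$, $\big|\partial_h^a\mu_h\langle\phi,\zeta\rangle[y,\cdot\,]\big|\le C\epsilon^{(a-1)/2}|\phi|_4|y|_4$.*

*(c) Let $a\ge0$ and $\phi\in\ell^4(\Lambda;\mathcal G^{\otimes a}\otimes\mathcal H)$. Contract the $a$ tensor slots of $\phi$ with those of $\partial_h^a$. Then $|\partial_h^a\Gamma_h[\phi,y,\cdot\,]|\le C\epsilon^{(a+1)/2}|\phi|_4|y|_4$.*

*(d) For $\zeta=\chi$, $h=0$ and $\mathcal H$-valued $\phi$,*
$$\big|\Gamma_0[\phi,y,\cdot\,]-\tfrac12\langle\phi,\chi''(0)[y,\cdot\,]\rangle\big|\le C\epsilon\,\Upsilon(\xi)\,|\phi|_6|y|_6,\qquad\|\Upsilon\|_6\le Cm^{1/3},$$
$$\big|\partial_h^2\mu_h\langle\phi,\chi\rangle[y,\cdot\,]-\langle\phi,\chi''(0)[y,\cdot\,]\rangle\big|\le C\epsilon\, m^{1/3}|\phi|_6|y|_6 .$$

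*Proof.* The pointwise product of bounded maps $\mathcal H_1\to\ell^2$ and $\mathcal H_2\to\ell^2$ is a bounded map $\mathcal H_1\otimes\mathcal H_2\to\ell^2$: it is their tensor product followed by restriction to the diagonal. Differentiate the SDE $a$ times in $h$ and apply Duhamel's formula. By induction on $a$, the maps $\partial_h^a\xi_t$ and $\partial_h^a\zeta(\xi_t)$ have operator norm at most $C\epsilon^{(a-1)/2}$, uniformly in $t$, $h$ and the noise.

Take $\xi_0\sim\mu$. Then $\mathbb E\zeta(\xi_t)\to\mu_h\zeta$ as $t\to\infty$. All $h$-derivatives converge too, because they are uniformly bounded. This proves (a). The same bounds show that at each site the tensors $\partial_h^a\zeta_p^{(j)}(\xi_t)$ and $\partial_h^aW^{(j+1)}(\xi_t(p))$ have Hilbert–Schmidt norm at most $C\epsilon^{(j+a-1)/2}$, for $j\ge1$.

The second variation of $\langle\phi,\zeta(\xi_t)\rangle$ in the directions $y,z$ is
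$$\langle\phi,\zeta''(\xi_t)[y_t,z_t]\rangle-\int_0^t\big\langle J_{t,s}^*\zeta'(\xi_t)^*\phi,\;W'''(\xi_s)[y_s,z_s]\big\rangle\,ds.\tag{13}$$
For variations of $\xi_0$ we have $y_t=J_{t,0}y$, and $\Gamma_h$ is the expectation of (13) integrated over $t$. For variations of $h$ we have $y_t=\int_0^tJ_{t,s}y\,ds$, and $\partial_h^2\mu_h\langle\phi,\zeta\rangle$ is the limit of the expectation of (13).

Differentiate (13) a further $a$ times in $h$, using
$$\partial_hJ_{t,s}=-\int_s^tJ_{t,u}\,\partial_h\mathsf a(\xi_u)\,J_{u,s}\,du.$$
Each resulting term is a sum over sites of a pointwise product of three chains of operators, applied to $\phi$, $y$ and $z$ respectively. Each operator in a chain is a propagator, a bounded lattice shift, or pointwise tensor multiplication by one of the bounded tensors above. These tensors occupy disjoint groups of the $a$ slots, and together they contribute a factor $\epsilon^{(a+1)/2}$. The time integrals converge exponentially.

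Fix two of the three arguments, in $\ell^{s_1}$ and $\ell^{s_2}$. Apply their chains, multiply the results by Hölder's inequality, and apply the transposed third chain. This bounds the kernel in the third argument in $\ell^s(\Lambda;\mathcal G^{\otimes a})$, where $1/s=1/s_1+1/s_2$. Fixing $\phi,y\in\ell^4$ gives (b). Fixing $y\in\ell^4$ and $z\in\ell^2(\Lambda;\mathcal H)$ gives a kernel in $\ell^{4/3}$, and (c) follows by duality.

For (d), use $|\chi'|\le C\sqrt\epsilon|\xi|$ and $|\chi''-\chi''(0)|\le C\epsilon|\xi|$, where $|\xi|$ refers to the two triangles involved, together with
$$J_{t,0}y-e^{-t}y=-\int_0^tJ_{t,s}\,\mathsf a(\xi_s)\,e^{-s}y\,ds .$$
For variations of $\xi_0$, these show that (13) differs from $e^{-2t}\langle\phi,\chi''(0)[y,z]\rangle$ by terms that carry a factor $\epsilon$ and one factor $|\xi_s|$. Apply Hölder's inequality with exponents $6,6,6,2$ for $\phi,y,\xi_s,z$, and integrate over $t$. This gives the first bound with
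$$\Upsilon(\xi)=\int_0^\infty e^{-s/2}\,\mathbb E_\xi|\xi_s|_6\,ds,$$
and $\|\Upsilon\|_6\le Cm^{1/3}$ by stationarity. For the second bound take $\xi_0\sim\mu$ and compare $y_t,z_t$ with $(1-e^{-t})y,(1-e^{-t})z$ in the same way. ∎

### The velocity

Let $\sigma$ be the covariance operator of $\xi$ under $\mu$. It is a Fourier multiplier, and $\sigma_k=1+O(\sqrt\epsilon)$ by Lemma 4(b).

**Lemma 6.** *There are a multiplier $A'$ and a vector $U'\in\mathbb R^2$ with $|U'|\le C\sqrt\epsilon$ such that $\chi-A'\eta$ is uncorrelated with $\xi$ under $\mu$, and*
$$|A'(k)-iU'\cdot k|\le C\sqrt\epsilon\,|k|^2.$$

*Proof.* Take $h=0$. Put $\mathcal R=\int_0^\infty e^{-t}\mathcal P^0_t\,dt$ and $\Pi u=u-\mu u$. By Duhamel's formula and the Markov property, $\theta=\theta_0\langle e_k,\xi\rangle$ satisfies $\theta=e_k-\mathcal RP\mathsf a\theta$. By (12), $\mu\theta=\sigma_ke_k$. Hence
$$\theta=\sigma_ke_k-\Pi\mathcal RP\mathsf a\theta.$$

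On functions $u:\mathcal G\to(\mathbb C^2)^\Lambda$ use the norm
$$[u]=\sup_\xi|u(\xi)|_4+\tau'\epsilon^{-1/2}\sup_{\xi\ne\xi'}\frac{|u(\xi)-u(\xi')|_{4/3}}{|\xi-\xi'|}.$$
In this norm:

- $\mathcal R$ is a contraction, by synchronous coupling;
- $\Pi$ has norm at most $2$;
- $P_k=e^{-ik\cdot p}Pe^{ik\cdot p}$ has norm at most $C_P$;
- $\mathsf a$ has norm at most $\sup|\mathsf a_p|+C\tau'$, by Hölder's inequality.

Fix $\tau'>0$ small enough for the following Neumann series to converge. For a constant unit vector $z\in\mathbb C^2$ define the translation-covariant fields
$$u_k=(1+\Pi\mathcal RP_k\mathsf a)^{-1}z,\qquad u_k^\dagger=(1+\mathsf aP_{-k}\mathcal R\Pi)^{-1}\chi'^*\mathbf 1,$$
where $\mathbf 1$ is the constant function on $\Lambda$. Both have norm at most $Cm^{1/2}$.

Define $\gamma(k)\in\mathbb C^2$ by $\gamma(k)\cdot z=\mu\big(\chi_0'[e^{ik\cdot p}u_k]\big)$. The equation for $\theta$ and (12) give
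$$\operatorname{Cov}(\chi_p,\langle e_k,\xi\rangle)=\sigma_k\,\gamma(k)\cdot e_k(p).$$
So $A'(k)=\gamma(k)\cdot d(k)$ has the required orthogonality property. The vector $\gamma(0)$ is real. It is $O(\sqrt\epsilon)$, because $\|\chi_0'\|_2\le C\sqrt\epsilon$ and $\|u_k(p)\|_2\le C$.

It remains to prove $|\gamma(k)-\gamma(0)|\le C\sqrt\epsilon|k|$. Removing the phase $e^{ik\cdot p}$ costs $C\sqrt\epsilon|k|$. By translation invariance, the resolvent identity and the symmetry of $\mathcal R$,
$$\mu\big(\chi'_0[u_k-u_0]\big)=-m^{-2}\mu\big\langle\Pi u_k^\dagger,\,(P_k-P)\,\Pi\mathcal R\mathsf au_0\big\rangle.$$
If $[u]\le Cm^{1/2}$, then $\langle\mathsf s_\ell,u\rangle$ is $C\sqrt\epsilon$-Lipschitz, since $|\mathsf s_\ell|_4=m^{-1/2}$. By (6) it has variance at most $C\epsilon$. By Plancherel's identity the last display is therefore bounded by
$$C\epsilon m^{-2}\sum_\ell|\hat P(\ell+k)-\hat P(\ell)|\le C\epsilon m^{-2}\sum_\ell\min(1,|k|/|\ell|)\le C\epsilon|k|.\qquad∎$$

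We take $U=U_1+U'$. Define $Te_k=i(U\cdot k)1_{|k|<1}\,e_k$, and let $\mathbb T$ be the sum of $T$ over the slots of a tensor.

## 5. The generator on polynomials

Define $\mathsf B:\mathcal G\to\mathcal G^{\otimes2}$ through its transpose, $\mathsf B^*(y\otimes z)=\frac12D\chi''(0)[y,z]$. In Fourier variables,
$$\mathsf Be_k=\frac{\sqrt{\epsilon\omega_k}}{2m}\sum_{\ell+\ell'=k}\mathsf Q(\ell,\ell')\,e_\ell\otimes e_{\ell'}.\tag{14}$$
The kernel $\mathsf Q$ is bounded. As $\ell,\ell',\epsilon\to0$,
$$\mathsf Q(\ell,\ell')=-\hat Q[\mathsf n_\ell,\mathsf n_{\ell'}]+o(1),$$
where $\mathsf n_\ell$ is the unit vector along $\Sigma^{1/2}(\ell_1-\ell_2,\ell_2)$.

On symmetric tensors of degree $n$ put
$$\mathcal Af=n\operatorname{Sym}(\mathsf B\otimes1)f,\qquad\mathcal A^*f=n(n-1)\operatorname{Sym}(\mathsf B^*\otimes1)f,\qquad\mathbb L=-\tfrac v2\Omega+\mathcal A-\mathcal A^*.$$
The operators $\mathcal A$ and $\mathcal A^*$ are adjoint for the Fock inner product $n!\langle\cdot,\cdot\rangle$. Let $K=1/\log M$ and $\hat I=1_{\mathcal O}I$.

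**Proposition 7.** *Fix $n\ge1$. Let $f$ be real and symmetric of degree $n$, with $|f|\le C$, and supported on $\{\Omega\le2K^2\}$. Uniformly in such $f$ and in $|g|\le1$,*
$$\pi\Big(g\,\big[\mathcal L\hat I(f)+\hat I(\mathbb Tf)\big]\Big)=\mathcal E\big(\tilde g,I(\Omega^{-1}\mathbb Lf)\big)+o(1)\,|f|_+\mathcal D(g)^{1/2}+\mathrm{negl}.$$

*Proof. Step 1: generating function.* Put $H=D^*h$ and $\mathsf e(t)=(e^{\sqrt\epsilon t}-1)/\sqrt\epsilon$. Define
$$F_h=\epsilon^{-1/2}\langle\mathsf e(H),\tilde r\rangle+\langle Th,\xi\rangle,\qquad\mathcal W(h)=\mu(\tilde{\mathcal L}Z_h).$$
We have $\tilde{\mathcal L}Z_h=\epsilon^{-1/2}\langle\mathsf e(H),\tilde r\rangle Z_h$ and $\partial_hZ_h=\xi^\circ Z_h$. Therefore
$$F:=\tilde{\mathcal L}I(f)+I(\mathbb Tf)=\{F_h^\circ\}f+\{\mathcal W\}f.$$
By Lemmas 1 and 4(a), every tensor $\partial^a\mathcal W(0)$ is negligible. So $\{\mathcal W\}f$ and its gradient are negligible in $L^2(\mu)$.

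Up to a term independent of $\xi$,
$$F_h=\langle H,\chi\rangle+\langle(A^*+T)h,\xi\rangle+\langle\mathsf e(H)-H,\rho\rangle.\tag{15}$$
Each of the three terms has the form $\langle\phi(h),\zeta\rangle$ with $\phi(0)=0$. Consider the tensors $\partial^j\phi(0)f$, $j\ge1$.

- For the first term they have norm at most $C|f|_+$.
- For the second they have norm $o(1)|f|_+$, because on the relevant frequencies (5) gives
$$|A^*(k)+T(k)|=|A(k)-T(k)|\le C(\sqrt\epsilon+K)\sqrt{\omega_k}.\tag{16}$$
- For the third they have norm at most $C\sqrt\epsilon|f|_+$.

*Step 2: passing to $\mu$.* Apply (11) to $F_h$. For the first term of (15) use $|\chi'|\le C\sqrt\epsilon|\xi|$, Hölder's inequality site by site, and Lemma 4(a). For the other two use $|\zeta'|\le C$. This gives
$$\mathcal E(F)^{1/2}\le C\|\nabla F\|_2=o(1)|f|_++\mathrm{negl}.$$
By Lemma 3, the left side of the proposition equals $\mu(\tilde g\{F_h^\circ\}f)$ up to admissible errors. By (12),
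$$\mu(\tilde g\{F_h^\circ\}f)=\mu\langle\nabla\tilde g,\mathcal X\rangle,\qquad \mathcal X=\{(\theta_hF_h)^\circ\}f+\{\mathcal M\}f,$$
where $\mathcal M(h)=\mu_h\theta_hF_h=\operatorname{Cov}_{\mu_h}(F_h,\xi)$. For vector fields, write $\mathcal X\simeq\mathcal X'$ if $\|\omega^{-1/2}(\mathcal X-\mathcal X')\|_2=o(1)|f|_++\mathrm{negl}$.

*Step 3: the fluctuating part.* We claim that
$$\{(\theta_hF_h)^\circ\}f\simeq nI^1((\mathsf B\otimes1)f).\tag{17}$$
The difference of the two sides is linear in $f$ and commutes with translations. Components of $f$ with different total frequencies thus give orthogonal errors, and we may assume that $f$ has a single total frequency. Then $f'=\partial^j\phi(0)f$ satisfies $|f'(p)|=|f'|/m$ at every site $p$. If $\Phi$ is obtained by applying $I$ to some of the remaining slots of $f'$, Lemma 4(a) gives
$$\big\||\Phi|_4\big\|_2\le Cm^{-1/2}|f'|,\qquad\big\||\Phi|_6\big\|_6\le Cm^{-2/3}|f'|.$$

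Fix $\ell$, and let $Y_h=\langle e_\ell,\theta_hF_h\rangle$ and $Y^0_h=\langle\mathsf Bh,e_\ell\otimes\xi\rangle$. By Leibniz's rule, each $\{\nabla Y\}_if$ is a finite sum of terms $\partial_h^a\Gamma_h[\Phi,e_\ell,\cdot\,]$ at $h=0$. Since $|e_\ell|_4=m^{-1/2}$, Lemma 5(c) bounds such a term in $L^2(\mu)$ by $C\epsilon^{(a+1)/2}m^{-1}|f'|$.

This is $o(1)\sqrt\epsilon\,m^{-1}|f|_+$, except for the first term of (15) with $a=0$. By Lemma 5(d) and $|e_\ell|_6=m^{-2/3}$, that term equals $\{\nabla Y^0\}_if+O(\epsilon m^{-1}|f|_+)$. Hence (11) gives, uniformly in $\ell$,
$$\|\{(Y-Y^0)^\circ\}f\|_2=o(1)\sqrt\epsilon\,m^{-1}|f|_+.$$
Because $\xi^\circ Z_h=\partial_hZ_h$, we have $\{(Y^0)^\circ\}f=\langle e_\ell,nI^1((\mathsf B\otimes1)f)\rangle$. Sum the squared errors with weights $\omega_\ell^{-1}$ and use (3). This proves (17).

*Step 4: the mean part.* The field $\{\mathcal M\}f$ is the sum over $a\ge1$ of $\binom naI^1(\partial^a\mathcal M(0)f)$, where the free slot is the output of $\mathcal M$. For $a=1$, Lemma 6 and (5) give
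$$\partial\mathcal M(0)=\sigma(A^*+A'^*+T)=-(\tfrac v2+o(1))\,\omega$$
on frequencies $O(K)$.

For $a\ge2$, first differentiate $\mathcal W(h)=\epsilon^{-1/2}\langle\mathsf e(H),\mu_h\tilde r\rangle$. Writing $\bar\xi(h)=\mu_h\xi$, we obtain
$$\mathcal M(h)=\partial\mathcal W(h)-D\mu_h\chi-A\bar\xi(h)-D[\mathsf e(H)\mu_h\tilde r]+\partial\bar\xi(h)[Th].$$
The map $\partial^a\bar\xi(0)$ conserves total frequency modulo $2\pi$. All input frequencies are $O(K)$, so it conserves total frequency exactly. The $a$-th derivative of the last term, applied to $f$, is thus $T\partial^a\bar\xi(0)f$. Consequently
$$\partial^a\mathcal M(0)f=-D\,\partial_h^a\mu_h\chi\,f-(A-T)\,\partial^a\bar\xi(0)f-D\,\partial_h^a[\mathsf e(H)\mu_h\tilde r]f+\mathrm{negl}.\tag{18}$$
In the third term at least one derivative falls on $\mathsf e(H)$. By Lemma 5(a) and $\|\omega^{-1/2}D\|\le1$, that term is $O(\sqrt\epsilon|f|_+)$ after applying $\omega^{-1/2}$.

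For the first two terms, Lemma 5(b) shows that the Fourier matrix elements of $G=\partial_h^a\mu_h\zeta|_{h=0}$ satisfy
$$\sum_{k_2,\dots,k_a}|G(k;k_1,\dots,k_a)|^2\le C\epsilon^{a-1}m^{-2}.$$
They vanish unless $k=\sum k_i$. Cauchy–Schwarz with weight $\omega_{k_1}$, together with (3), gives
$$|Gf|\le C\epsilon^{(a-2)/2}|f|_+.\tag{19}$$
By (16) and (19), the second term of (18) can be discarded. By (19), so can the first term when $a\ge3$. When $a=2$, Lemma 5(d) shows that the matrix elements of $\partial_h^2\mu_h\chi-\chi''(0)$ are $O(\epsilon/m)$. The same argument then replaces the first term by $-2(\mathsf B^*\otimes1)f$.

*Step 5: conclusion.* We have shown that $\mathcal X\simeq I^1(c)$, where
$$c=n(\mathsf B\otimes1)f-\tfrac v2n\,\omega_{(1)}f-n(n-1)(\mathsf B^*\otimes1)f .$$
The symmetrisation of $c$ is $\mathbb Lf$. By (14), (3) and the argument for (19), we have $|\omega_{(1)}^{-1/2}c|\le C|f|_+$. The second formula of Lemma 4(c) and the bound on $\mathcal E(\tilde g)$ in Lemma 3 finish the proof. ∎

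## 6. The effective diffusivity

In the variables (14), splitting a frequency $k_1$ into $\ell$ and $k_1-\ell$ changes $\Omega$ into
$$\Omega'=\Omega-\omega_{k_1}+\omega_\ell+\omega_{k_1-\ell}\asymp\Omega+|\ell|^2.$$
The tensors $\mathsf Be_k$ have disjoint Fourier supports. For any function $\phi$ we therefore have
$$|\phi(\Omega)\mathcal Af|^2\le C|f|_+^2\,\sup\ \epsilon m^{-2}\sum_\ell\phi(\Omega')^2,\tag{20}$$
where the supremum is over the support of $f$. By (3) and duality, $\mathcal A$, $\mathcal A^*$ and $\mathbb L$ are bounded from $|\cdot|_+$ to $|\cdot|_-$ in each degree.

Put
$$\nu_\epsilon(x)=\nu\big(\tfrac\epsilon2\log_+\tfrac1x\big),\qquad \mathbb S=\tfrac v2\,\nu_\epsilon(\Omega)\,\Omega .$$
For small $\epsilon$ we have $1\le\nu_\epsilon(\Omega)\le\nu(\lambda_0+1)$.

**Lemma 8.** *In each fixed degree $n$,*
$$\big|\mathcal A^*\mathbb S^{-1}\mathcal Af-(\mathbb S-\tfrac v2\Omega)f\big|_-=o(1)|f|_+.$$

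*Proof.* Expanding one symmetrisation gives
$$(n+1)!\,\langle\mathcal Af',\mathbb S^{-1}\mathcal Af\rangle=2n\,n!\sum_{i<j}\big\langle(\mathsf Bf')_{ij},\mathbb S^{-1}(\mathsf Bf)_{12}\big\rangle,$$
where the subscripts indicate the slots created by $\mathsf B$.

*Off-diagonal terms.* By symmetry it suffices to treat $ij=13$ and $ij=34$. In the first case fix $k_1+k_2+k_3$ and $k_4,k_5,\dots$. In the second fix $k_1+k_2$, $k_3+k_4$ and $k_5,k_6,\dots$. In both cases two free frequencies $k,\ell$ remain. The factor $\omega_{(1)}^{1/2}f$ depends only on one of them, and $\omega_{(1)}^{1/2}f'$ only on the other. The kernel between them is at most $C\epsilon m^{-2}(|k|^2+|\ell|^2)^{-1}$. Since
$$m^{-2}\sum_{\ell\ne0}\frac1{|\ell|(|k|^2+|\ell|^2)}\le \frac C{|k|},$$
Schur's test bounds these terms by $C\epsilon|f|_+|f'|_+$.

*The diagonal term.* It is the bilinear form of the multiplier $\sum_i\omega_{k_i}\mathcal Q_i$, where
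$$\mathcal Q_1=\frac{\epsilon}{vm^2}\sum_\ell\frac{|\mathsf Q(\ell,k_1-\ell)|^2}{\Omega'\,\nu_\epsilon(\Omega')}$$
and the other $\mathcal Q_i$ are defined likewise.

Fix a large $B$. The ranges $|\ell|\le B\sqrt\Omega$ and $|\ell|\ge1/B$ contribute $O_B(\epsilon)$. On the remaining range we may replace $\Omega'$ by $2\omega^0(\ell)$, replace $|\mathsf Q|^2$ by $\hat Q[\mathsf n_\ell,\mathsf n_\ell]^2$, and replace the sum by an integral. The last replacement uses $\sqrt\Omega\ge c/m$. By (3), the total error is $O(1/B)+o(1)$.

The angular mean of $\hat Q[\mathsf n,\mathsf n]^2$ is $w^2/2$. Use polar coordinates for $\Sigma^{1/2}(\ell_1-\ell_2,\ell_2)$ and substitute $s=-\epsilon\log(\text{radius})$. Letting $B\to\infty$ and using (2), we find, uniformly in the frequencies,
$$\mathcal Q_1=\frac{w^2}{8\pi v\sqrt{\det\Sigma}}\int_0^{\frac\epsilon2\log_+(1/\Omega)}\frac{ds}{\sqrt{1+\mathfrak cs}}+o(1)=\frac v2\big(\nu_\epsilon(\Omega)-1\big)+o(1).\qquad∎$$

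Call a real symmetric tensor $f^0$ of fixed degree *macroscopic* if $|f^0|\le C$ and all its frequencies satisfy $c/M\le|k|\le C/M$. For a fixed integer $n_0$ define
$$f^j=(\mathbb S^{-1}\mathcal A)^jf^0,\qquad\mathcal Cf^0=1_{\Omega\le K^2}\sum_{j=0}^{n_0}f^j.$$
On macroscopic tensors the linear map $\mathcal C$ commutes with $\mathbb T$, because it conserves total frequency exactly. From now on $\nu=\nu(\lambda)$. Put
$$\operatorname{Res}(f^0)=M^2\Big[\mathcal L\hat I(\mathcal Cf^0)+\hat I(\mathbb T\mathcal Cf^0)+\tfrac{v\nu}2\hat I(\Omega f^0)\Big].$$

**Proposition 9.** *For macroscopic $f^0$ we have $|\mathcal Cf^0-f^0|=O(\sqrt\epsilon)$ and $|\mathcal Cf^0|_+=O(1/M)$. There are $C_1$ and $\vartheta_0<1$, independent of $n_0$, such that for all $g$*
$$|\pi(g\operatorname{Res}(f^0))|\le\big(C_1\vartheta_0^{n_0}+o(1)\big)M\mathcal D(g)^{1/2}+o(1)\sup|g|.\tag{21}$$

*Proof.* In the Fock inner product, Lemma 8 gives
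$$\langle f^{j+1},\mathbb Sf^{j+1}\rangle=\langle f^j,\mathcal A^*\mathbb S^{-1}\mathcal Af^j\rangle\le(\vartheta_0^2+o(1))\langle f^j,\mathbb Sf^j\rangle,$$
with $\vartheta_0^2=1-1/\nu(\lambda_0+1)$. Thus $M|f^j|_+\le C\vartheta_0^j+o(1)$, with $C$ independent of $j$.

Each $f^j$ is supported on $\{\Omega\ge c_jM^{-2}\}$. We apply (20) three times.

- With $\phi(x)=1/x$ it gives $|f^j|=O(\sqrt\epsilon)$ for $j\ge1$.
- With $\phi(x)=x^{-1/2}1_{x>K^2}$ it gives $M|1_{\Omega>K^2}f^j|_+=O(\sqrt{\epsilon\log(1/K)})=o(1)$.
- With $\phi(x)=x^{-1/2}1_{c\le M^2x\le C}$ and duality it gives $M|\mathcal A^*f^0|_-=O(\sqrt\epsilon)$.

Now use $\mathcal Af^j=\mathbb Sf^{j+1}$, and use Lemma 8 for $\mathcal A^*f^{j+1}$. The sum telescopes:
$$\mathbb L\mathcal Cf^0+\mathbb Sf^0=(\mathbb S-\tfrac v2\Omega)f^{n_0}+\mathbb Sf^{n_0+1}+o(1/M)\quad\text{in }|\cdot|_-.$$
On the support of $f^0$ we have $\nu_\epsilon(\Omega)\to\nu$. So we may replace $\mathbb Sf^0$ by $\frac{v\nu}2\Omega f^0$.

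By homogeneity assume $\sup|g|=1$. Lemma 3 and the first formula of Lemma 4(c) give
$$\pi\big(g\hat I(M^2\Omega f^0)\big)=M^2\mathcal E(\tilde g,I(f^0))+O(\mathcal D(g)^{1/2})+o(1).$$
Combining this with Proposition 7,
$$\pi(g\operatorname{Res}(f^0))=M^2\mathcal E\Big(\tilde g,I\big(\Omega^{-1}[\mathbb L\mathcal Cf^0+\tfrac{v\nu}2\Omega f^0]\big)\Big)+o(1)\big(M\mathcal D(g)^{1/2}+1\big).$$
Cauchy–Schwarz, Lemma 4(b) and Lemma 3 give (21). ∎

## 7. Proof of the theorem

Let $\xi(t)=D\eta(t)$ for the particle system. By Poisson summation,
$$\mathcal Y_t(\varphi)=\langle e^{M^2tT}h^\varphi,\xi(M^2t)\rangle,\qquad h^\varphi=m^{-1}\sum_{k\ne0}\hat\varphi(Mk)\,\omega_k^{-1/2}e_k,$$
and $h^\varphi$ is macroscopic.

By Lemmas 2(c) and 4(a), $\|\hat I(c)\|_{L^2(\pi)}\le C|c|+\mathrm{negl}$ for bounded $c$. By Lemma 2(a), the expected number of exits from $\mathcal O$ in a time $O(M^2)$ is negligible. With probability tending to one, the process therefore stays in $\mathcal O$ during such a time.

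### Finite-dimensional distributions

Let $h\in\mathcal G$ be macroscopic. Under $\mu$, the variable $\langle h,\xi\rangle$ has mean zero and variance $|h|^2+o(1)$. By Lemma 5(a), its higher cumulants are $O(\sqrt\epsilon)$. By Lemma 2(c), $1_{\mathcal O}\langle h,\xi\rangle$ is thus asymptotically $N(0,|h|^2)$ under $\pi$, with convergence of all moments. Also, as a polynomial in $\langle h,\xi\rangle$, $I(h^{\otimes n})$ has coefficients within $o(1)$ of those of the Hermite polynomial $\mathrm{He}_n(\,\cdot\,;|h|^2)$ with variance parameter $|h|^2$.

Fix $t$ and $n\ge1$. For $0\le s\le t$ put
$$h_s=\exp\big(M^2sT-\tfrac{v\nu}2M^2(t-s)\omega\big)h,\qquad\Psi_s=\hat I(\mathcal Ch_s^{\otimes n}).$$
By the first claim of Proposition 9, applied to $M^2\Omega h_s^{\otimes n}$,
$$(\partial_s+M^2\mathcal L)\Psi_s=\operatorname{Res}(h_s^{\otimes n})+o(1)\quad\text{in }L^2(\pi),$$
uniformly in $s$.

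For $|g|\le1$ let $g_s=e^{M^2s\mathcal L^*}g$, where $\mathcal L^*$ is the adjoint in $L^2(\pi)$. Then $|g_s|\le1$ and $\int_0^tM^2\mathcal D(g_s)\,ds\le\frac12$. Integrating the derivative of $\pi(g_s\Psi_s)$ and using (21) gives
$$\big\|\mathbb E[\Psi_t(\xi(M^2t))\mid\xi(0)]-\Psi_0\big\|_{L^1(\pi)}\le C_1\sqrt t\,\vartheta_0^{n_0}+o(1).$$
Moreover $\Psi_s-\hat I(h_s^{\otimes n})\to0$ in $L^2(\pi)$. Take the limit in the parameters first, and then let $n_0\to\infty$. We obtain
$$\mathbb E\big[1_{\mathcal O}\mathrm{He}_n(\langle h_t,\xi(M^2t)\rangle;|h_t|^2)\mid\xi(0)\big]-1_{\mathcal O}\mathrm{He}_n(\langle h_0,\xi(0)\rangle;|h_0|^2)\to0\quad\text{in }L^1.$$

The series $e^{iy+s/2}=\sum_ni^n\mathrm{He}_n(y;s)/n!$ converges in $L^2(N(0,s))$, uniformly for bounded $s$. Truncating it and using the convergence of moments, we get
$$\mathbb E\big[e^{i\langle h_t,\xi(M^2t)\rangle}\mid\xi(0)\big]-e^{i\langle h_0,\xi(0)\rangle-(|h_t|^2-|h_0|^2)/2}\to0\quad\text{in }L^1 .$$
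This is Mehler's formula for an Ornstein–Uhlenbeck process, and it holds for every macroscopic $h$. Iterating it with the Markov property shows that the finite-dimensional distributions of $\mathcal Y$ are asymptotically centred Gaussian with covariance
$$\big\langle h^{\varphi_1},e^{-v\nu M^2|t-s|\omega/2}h^{\varphi_2}\big\rangle.$$
This converges to (1).

### Tightness

We use two known results.

1. **The Kipnis–Varadhan inequality** in its time-dependent form [CLO, Lemma 4.3]. For a stationary Markov chain $X$,
$$\mathbb E\sup_{t\le t_0}\Big|\int_0^tF_s(X_s)\,ds\Big|^2\le C\int_0^{t_0}\|F_s\|_{-1}^2\,ds,$$
where $C$ is universal and $\|\cdot\|_{-1}$ is the norm dual to the Dirichlet form.

2. **Aldous's criterion** [A, Proposition 1.2]. Suppose a sequence of martingales is uniformly integrable at each time and converges in finite-dimensional distributions to a continuous process. Then it converges in the Skorokhod space.

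Suppose that $|\pi(gF_s)|\le aM\mathcal D(g)^{1/2}+a'\sup|g|$ for all $g$ and $s$. By the Hahn–Banach theorem, $F_s$ is the sum of two functions. One has $\|\cdot\|_{-1}$ norm at most $a$ for the generator $M^2\mathcal L$, and the other has $L^1(\pi)$ norm at most $a'$. Hence
$$\mathbb E\sup_{t\le t_0}\Big|\int_0^tF_s(\xi(M^2s))\,ds\Big|\le C(t_0)\,(a+a').\tag{22}$$

We first show that the corrector is small uniformly in time. Fix $n_0$, and put $f'=\mathcal Ch^\varphi-h^\varphi$ and $u_s=I(e^{M^2s\mathbb T}f')$. Expand $u_0^2=I(c)$, where $c$ has components $\mu(\nabla^ju_0^2)/j!$. The tensor $c$ is supported on $\{\Omega\le2K^2\}$. Leibniz's rule, Lemma 4(a) and Proposition 9 give
$$|c|\le C,\qquad |c|_+\le C|f'|\,|f'|_+=o(1/M).$$

On frequencies $O(K)$, the cumulants of $\mu$ of any fixed order are supported on total frequency exactly zero. For tensors $f$ with such frequencies, it follows that $I(e^{a\mathbb T}f)(\xi)=I(f)(e^{-aT}\xi)$. Hence $u_s^2=I(e^{M^2s\mathbb T}c)$.

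By Proposition 7 and the boundedness of $\mathbb L$, the bound (22) applies to $(\partial_s+M^2\mathcal L)(1_{\mathcal O}u_s^2)$ with $a,a'=o(1)$. The constant term of $c$ contributes negligibly, by Lemma 3. The Dynkin martingale of $1_{\mathcal O}u_s^2$ has variance
$$2M^2\int_0^{t_0}\mathcal D(1_{\mathcal O}u_s^2)\,ds=o(1),$$
by Lemmas 3 and 4(b). Also $\pi(1_{\mathcal O}u_0^2)=o(1)$. Therefore
$$\mathbb E\sup_{s\le t_0}(1_{\mathcal O}u_s^2)(\xi(M^2s))\to0 .\tag{23}$$

Now apply Dynkin's formula to $\hat I(\mathcal Ce^{M^2sT}h^\varphi)$. Use (21), (22), (23) and $|M^2\omega h^\varphi+h^{\Delta_b\varphi}|\to0$. Writing $\hat{\mathcal Y}=1_{\mathcal O}\mathcal Y$, we find that
$$\hat{\mathcal Y}_t(\varphi)-\hat{\mathcal Y}_0(\varphi)-\frac{v\nu}2\int_0^t\hat{\mathcal Y}_s(\Delta_b\varphi)\,ds\tag{24}$$
is a martingale plus an error. The supremum of the error over $[0,t_0]$ has expectation at most $C\vartheta_0^{n_0}+o(1)$, with $C$ independent of $n_0$. Letting $n_0\to\infty$ sufficiently slowly makes this expectation $o(1)$.

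The variables $\hat{\mathcal Y}_s(\varphi)$ and $\hat{\mathcal Y}_s(\Delta_b\varphi)$ are bounded in $L^2$, uniformly in $s$. So the integral in (24) is tight in $C([0,t_0])$, and the martingales are uniformly integrable at each time. By the convergence already proved and approximation of the integral by Riemann sums, (24) converges in finite-dimensional distributions to a Brownian motion. Aldous's criterion upgrades this to convergence in the Skorokhod space.

Thus each $\mathcal Y(\varphi_i)$ is tight, with continuous limit points. These processes are therefore jointly tight, and the theorem follows. ∎
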